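\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title{Local limits of Weil-Petersson random surfaces at every cusp density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local geometry of Weil-Petersson random surfaces of genus $g$ with $n$ cusps in every regime of large area.

We prove that if $n/(2g-2+n)\to\alpha\in[0,1]$, these surfaces converge in the Benjamini-Schramm sense to an infinite random surface $\Su_\alpha$ with an explicit law. The family $(\Su_\alpha)$ joins the hyperbolic plane to the genus zero limit of Budd and Curien. This is the hyperbolic counterpart of the theorem of Budzinski and Louf on high genus triangulations.

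For $\alpha<1$ we also prove a linear isoperimetric inequality above the logarithmic scale, and deduce that the surface with its cusps truncated has logarithmic diameter.

The proofs rest on extending the method behind the large-$n$ Bessel asymptotics of Hide and Thomas to surfaces of arbitrary genus.

{\footnotesize\tableofcontents}
\end{abstract}

\section{Introduction}

Let $X$ be a hyperbolic surface of genus $g$ with $n$ cusps, sampled from the moduli space $\M_{g,n}$ with the Weil-Petersson probability measure. Its area is $|X|=2\pi\chi$, where $\chi=2g-2+n$. A basic question is what $X$ looks like from a typical point when $\chi$ is large.

The answer is known at the two extremes. Closed surfaces of large genus look like the hyperbolic plane $\HH$ \cite{Mi13,Monk}. Spheres with many cusps look like an infinite random surface constructed by Budd and Curien \cite{BC}. For random triangulations, the whole range between the corresponding extremes was the subject of a conjecture of Benjamini and Curien, proved by Budzinski and Louf \cite{BL}. In this paper we settle the problem for hyperbolic surfaces.

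We say that a sequence of pairs $(g,n)$ has \emph{density} $\alpha\in[0,1]$ if $\chi\to\infty$ and $n/\chi\to\alpha$. Every sequence with $\chi\to\infty$ has a subsequence with a density. The values $0<\alpha<1$ are those for which $n$ is proportional to $g$.

\subsection{Local limits}

We regard a ball $B(x,r)$ as a pointed Riemannian surface, up to isometry.

\begin{thm}\label{thm:local}
For each $\alpha\in[0,1]$ there is a random pointed complete hyperbolic surface $(\Su_\alpha,o)$ such that the following holds along every sequence of density $\alpha$ and for every $r>0$. If $x$ is a uniform point of $X$, the law of $B(x,r)$ converges in total variation to the law of the ball $B(o,r)\subset\Su_\alpha$. Moreover, for every bounded measurable $F$,
\[
\frac1{|X|}\int_XF(B(x,r))\,\dd x\longrightarrow\E\big[F(B(o,r))\big]\qquad\text{in probability.}
\]
\end{thm}

The law of $\Su_\alpha$ is given by formula (\ref{eq:law}) below, in terms of Bessel functions and genus zero Weil-Petersson measures. Our second result describes these surfaces. The \emph{unit horoball} of a cusp is the neighbourhood bounded by its horocycle of length $1$.

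\begin{thm}\label{thm:limit}
The surface $\Su_0$ is $\HH$, and $\Su_1$ is the surface of Budd and Curien. For $0<\alpha<1$, the surface $\Su_\alpha$ is almost surely homeomorphic to $\mathbb R^2\setminus\mathbb Z^2$, and each puncture is a cusp. The point $o$ lies in a unit horoball with probability $\alpha/2\pi$, so the laws are pairwise distinct.
\end{thm}

Thus the handles of $X$ are invisible in the limit even when their number is proportional to the area. They are felt only through the parameter $\alpha$.

\subsection{Isoperimetry and diameter}

Let $X^\circ$ be $X$ with its unit horoballs removed. In genus zero its diameter has order $n^{1/4}$ \cite{BC}. We show that any positive proportion of genus changes this completely.

\begin{thm}\label{thm:global}
Let $\alpha<1$. There are $c,C>0$ such that along any sequence of density $\alpha$, with probability tending to $1$:
\begin{enumerate}
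\item every connected subsurface $A\subset X$ with compact piecewise smooth boundary and $C\log\chi\leqslant|A|\leqslant\frac12|X|$ satisfies $\ell(\partial A)\geqslant c|A|$;
\item $\log\chi-C\leqslant\operatorname{diam}X^\circ\leqslant C\log\chi$, with distances measured in $X$.
\end{enumerate}
\end{thm}

\begin{rem}
A lower bound on $|A|$ is necessary. For $\alpha>0$ and any $\ep>0$, Proposition \ref{prop:discs} gives linearly many geodesics of length below $\ep$ that cut off two cusps.
\end{rem}

\subsection{Asymptotics of Weil-Petersson volumes}

Write $V_{g,n}(\ell_1,\dots,\ell_k)$ for the volume of the moduli space $\M_{g,n}(\ell_1,\dots,\ell_k)$, in which $k$ of the $n$ cusps are replaced by geodesic boundaries of the given lengths. Let $J_0,J_1,I_0$ be the usual Bessel functions, let $j_0$ be the first positive zero of $J_0$, and put
\[
\varphi(r)=J_0(\pi\sqrt r),\qquad Z(r)=\frac{\sqrt r}{4\pi}J_1(\pi\sqrt r),\qquad t_c=\frac{j_0^2}{\pi^2},\qquad\mu_c=Z(t_c).
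\]
We show in Lemma \ref{lem:param} that for each $\alpha\in[0,1]$ there is exactly one pair $t\in[0,t_c]$, $\sigma\in[t,1]$ such that, with $r_v=tv^2+\sigma(1-v^2)$,
\begin{equation}\label{eq:param}
\int_0^1\varphi(r_v)\,\dd v=0,\qquad Z(t)=\alpha\int_0^1Z(r_v)\,\dd v .
\end{equation}
Define
\[
\mu_\alpha=Z(t),\qquad f_\alpha(\ell)=\int_0^1I_0\Big(\frac\ell2\sqrt{r_v}\Big)\,\dd v .
\]

\begin{thm}\label{thm:vol}
Along any sequence of density $\alpha\in(0,1]$, for fixed $k$ and locally uniformly in the lengths,
\[
\frac{nV_{g,n-1}}{V_{g,n}}\to\mu_\alpha,\qquad\frac{V_{g,n}(\ell_1,\dots,\ell_k)}{V_{g,n}}\to\prod_{i=1}^kf_\alpha(\ell_i).
\]
\end{thm}

At $\alpha=1$ we have $f_1(\ell)=I_0(j_0\ell/2\pi)$, the function found by Hide and Thomas \cite{HT} for fixed genus. At $\alpha=0$ the formula gives $f_0(\ell)=\sinh(\ell/2)/(\ell/2)$, familiar from the large genus theory \cite{MP}.

\subsection{Related work}

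\subsubsection*{Few cusps}

Benjamini-Schramm convergence to $\HH$ goes back to Mirzakhani \cite{Mi13}. It was quantified by Monk \cite{Monk}, and by Le Masson and Sahlsten \cite{LS} for a slowly growing number of cusps. Mirzakhani also proved that closed random surfaces have a Cheeger constant bounded below and logarithmic diameter. Shen and Wu \cite{SW} extended the Cheeger bound to $n=o(\sqrt g)$ and showed that it fails when $n/\sqrt g\to\infty$ and $n=o(g)$. Nearly optimal spectral gaps with few cusps have recently been obtained in \cite{Hu,HHMTWZ}.

\subsubsection*{Many cusps}

For fixed genus, the volumes were studied by Manin and Zograf \cite{MaZ} and by Hide and Thomas \cite{HT}. Budd and Curien \cite{BC} proved the case $g=0$ of the total variation convergence in Theorem \ref{thm:local}, using an encoding by labelled trees. Budd and Lions \cite{BLi} studied the tight length spectrum when $n$ is much larger than $g$.

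Wang et al.\ \cite{W} recently obtained a large genus expansion of the volumes that is uniform in the number of cusps. Their volume asymptotics are much finer than ours, and we claim no priority for Theorem \ref{thm:vol} when $g\to\infty$. We give a short independent proof, which treats bounded and unbounded genus together. Our contribution is Theorems \ref{thm:local}, \ref{thm:limit} and \ref{thm:global}. To our knowledge, the local limit and the order of the diameter were not known for any $\alpha\in(0,1)$.

\subsubsection*{Random maps}

The surfaces $\Su_\alpha$ play the role of Curien's hyperbolic triangulations \cite{Cu}, which are the limits in \cite{BL}. Theorem \ref{thm:global} is the analogue of a theorem of Budzinski, Chapuy and Louf \cite{BCL}, and we follow their general plan of passing from ratios of partition functions to isoperimetry.

\subsection{Overview of the proofs}

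Our starting point is the method of \cite{HT}. When a recursion for intersection numbers splits a large surface in two, one side is small and planar. The recursion therefore becomes linear in the limit, with coefficients given by genus zero generating functions, and it can be solved by Bessel functions. In \cite{HT} this is applied to the KdV recursion, and the formula of Manin and Zograf controls the splittings and supplies the limit of $nV_{g,n-1}/V_{g,n}$. That formula is unavailable when $g$ grows, so we make two changes.

First, we use the KdV recursion only as an inequality, and linearise Mirzakhani's recursion instead. Its quadratic term has one marked point fewer on each side. The inequality then shows that splittings into two large parts are negligible, uniformly in $g$ and $n$. The Goulden-Jackson recursion is used in a similar way in \cite{BL}.

Second, we do not know in advance that the volume ratios converge. We borrow from \cite{BL} the use of Hausdorff's moment theorem, which writes any subsequential limit as a mixture of geometric solutions. Each of these is found by a Wiener-Hopf factorisation, whose kernel is essentially the spectral curve of Budd and Zonneveld \cite{BZ}. The dilaton equation then selects a single one.

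To pass to geometry, we expand a function of the ball around $x$ by inclusion-exclusion over short primitive loops at $x$. As in \cite{MP,AM}, we group the terms by the subsurface that the loops fill. The expansion is finite by the Margulis lemma, and only subsurfaces lying in punctured discs survive in the limit.

\subsection{Outline of the paper}

Section \ref{sec:back} collects the results we quote, and Section \ref{sec:prelim} proves the bound on splittings. Theorem \ref{thm:vol} is proved in Section \ref{sec:int}. Sections \ref{sec:local}, \ref{sec:global} and \ref{sec:limit} prove Theorems \ref{thm:local}, \ref{thm:global} and \ref{thm:limit}, in that order.

\subsection{Notation}

We write $a\ll b$ or $a=O(b)$ if $|a|\leqslant Cb$, with subscripts marking further dependence of $C$, and $a\asymp b$ if $a\ll b\ll a$. Area is denoted by $|\cdot|$ and length by $\ell(\cdot)$. We abbreviate ``with probability tending to $1$'' to w.h.p.

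\section{Background}\label{sec:back}

\subsection{Intersection numbers and Weil-Petersson volumes}

By \cite{Mi07b}, the volume is a polynomial with non-negative coefficients,
\begin{equation}\label{eq:poly}
V_{g,n}(\ell_1,\dots,\ell_n)=\sum_{d_1,\dots,d_n}[\tau_{d_1}\cdots\tau_{d_n}]_{g,n}\prod_{i=1}^n\frac{(\ell_i/2)^{2d_i}}{(2d_i+1)!}.
\end{equation}
We use orbifold volumes, so $V_{1,1}=\pi^2/12$. A bracket with a negative index, a negative genus or $\chi\leqslant0$ is zero. For a tuple $\mathbf d$ we write $\tau_{\mathbf d}=\prod_i\tau_{d_i}$.

\begin{lem}[{\cite[Lemma 3.2]{Mi13}}]\label{lem:basic}
For $\chi>0$ we have $[\tau_{\mathbf d}]_{g,n}\leqslant V_{g,n}$, and hence $V_{g,n}(\ell_1,\dots,\ell_k)\leqslant e^{\sum\ell_i/2}V_{g,n}$. Also $V_{g,n+1}\asymp\chi V_{g,n}$, with absolute constants.
\end{lem}

We need three recursions, due to Mirzakhani, Do and Norbury, and Liu and Xu. They are (Ia), (II) and (III) in \cite{MZ}. The first is the KdV equation
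\begin{equation}\label{eq:kdv}
[\tau_1\tau_0^{n+1}]_{g,n+2}=V_{g-1,n+4}+6\sum_{\substack{g_1+g_2=g\\n_1+n_2=n}}\binom n{n_1}V_{g_1,n_1+2}V_{g_2,n_2+2}.
\end{equation}
The second is the dilaton equation
\begin{equation}\label{eq:dil}
\chi\,[\tau_{\mathbf d}]_{g,n}=\sum_{l\geqslant1}\delta_l\,[\tau_l\tau_{\mathbf d}]_{g,n+1},\qquad\delta_l=\frac{(-1)^{l-1}l\pi^{2l-2}}{2(2l+1)!}.
\end{equation}
The third is Mirzakhani's recursion. For $\chi\geqslant2$ and $\mathbf d=(d_2,\dots,d_n)$ it reads $[\tau_d\tau_{\mathbf d}]_{g,n}=\sum_{L\geqslant0}a_L\Sigma_{d+L}$, where $a_L=(1-2^{1-2L})\zeta(2L)$ and
\begin{align}
\Sigma_e={}&8\sum_{j=2}^n(2d_j+1)\Big[\tau_{e+d_j-1}\prod_{i\ne j}\tau_{d_i}\Big]_{g,n-1}+16\sum_{k+k'=e-2}[\tau_k\tau_{k'}\tau_{\mathbf d}]_{g-1,n+1}\nonumber\\
&+16\sum_{k+k'=e-2}\ \sum_{\substack{g_1+g_2=g\\I\sqcup J=\{2,\dots,n\}}}[\tau_k\tau_{\mathbf d_I}]_{g_1,|I|+1}[\tau_{k'}\tau_{\mathbf d_J}]_{g_2,|J|+1}.\label{eq:sigma}
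\end{align}
Put $b_0=a_0=\frac12$ and $b_L=a_L-a_{L-1}$. Subtracting two instances of the recursion gives
\begin{equation}\label{eq:mirz}
[\tau_d\tau_{\mathbf d}]_{g,n}-[\tau_{d+1}\tau_{\mathbf d}]_{g,n}=\sum_{L\geqslant0}b_L\Sigma_{d+L}.
\end{equation}
We have $0<b_L\ll4^{-L}$ \cite[Lemma 3.1]{Mi13}, and $8b_1=\frac23\pi^2-4>1$. The series
\[
b(w)=\sum_{L\geqslant0}b_Lw^L=(1-w)\frac{\pi\sqrt w}{2\sin\pi\sqrt w}
\]
is holomorphic and has no zeros in $|w|<4$.

The only large genus estimate we use is the following consequence of \cite[Theorem 1.2]{MZ}. For an absolute constant $\kappa$ and all $g\geqslant1$,
\begin{equation}\label{eq:largeg}
\log V_{g,2}=2g\log g+\kappa g+O(\log(g+1)).
\end{equation}

\subsection{Genus zero}

Put $w_{k,j}=[\tau_k\tau_0^j]_{0,j+1}/j!$ and $W_k(x)=\sum_{j\geqslant2}w_{k,j}x^j$. Note that $Z'=\varphi/8$ and $Z(r)=-r\varphi'(r)/2\pi^2$. In particular $Z$ increases on $[0,t_c]$.

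\begin{thm}[\cite{KMZ,MaZ}, {\cite[Lemma 4.4]{HT}}]\label{thm:g0}
For $x\geqslant0$, the series $W_0(x)$ is finite if and only if $x\leqslant\mu_c$. If $x=Z(t)$ with $t\in[0,t_c]$, then for $|w|>1$,
\[
1+4\sum_{k\geqslant0}W_k'(x)\,w^{-k-1}=(1-t/w)^{-1/2}.
\]
\end{thm}

In the notation of \cite{HT}, $W_k'(x)=\Phi_k''(2\pi^2x)$, and $W_0'(Z(t))=t/8$.

\subsection{Mirzakhani's integration formula}

Let $\boldsymbol\gamma$ be an ordered multicurve with $k$ components. Let $\M(\boldsymbol\gamma,\boldsymbol\ell)$ be the product of the moduli spaces of the components of its complement, with boundary lengths $\boldsymbol\ell$.

\begin{thm}[\cite{Mi07a,Mi07b}]\label{thm:mif}
For a non-negative measurable function $F$ of the cut surface,
\[
\int_{\M_{g,n}}\sum_{\boldsymbol\gamma'\in\mathrm{MCG}\cdot\boldsymbol\gamma}F(X\setminus\boldsymbol\gamma')\,\dd X=C_{\boldsymbol\gamma}\int_{\mathbb R_+^k}\Big(\int_{\M(\boldsymbol\gamma,\boldsymbol\ell)}F\Big)\ell_1\cdots\ell_k\,\dd\boldsymbol\ell .
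\]
Here $C_{\boldsymbol\gamma}\leqslant1$, with equality if the curves cut off disjoint punctured discs from a surface with large $\chi$. The same formula holds on moduli spaces of surfaces with geodesic boundary.
\end{thm}

\subsection{Subsurfaces}\label{sec:sub}

A \emph{piece} of $X=\Gamma\backslash\HH$ is a component $Y$ of the complement of a finite, possibly empty, family of disjoint simple closed geodesics. We write $\partial Y$ for the boundary of its metric completion. The stabiliser in $\Gamma$ of a component of the preimage of $Y$ is a \emph{piece subgroup}. It is its own normaliser and contains the roots of its non-trivial elements. A \emph{disc} is a piece of genus zero with one boundary component and $m\geqslant2$ cusps.

Let $A\subset X$ be a closed subsurface with compact piecewise smooth boundary. Cut $X$ along the closed geodesics homotopic to components of $\partial A$. Each resulting piece has the same subgroup as exactly one component of $X\setminus\partial A$. The \emph{straightening} $A^*$ is the closure of the union of the pieces that correspond to components inside $A$. Then
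\begin{equation}\label{eq:straight}
\ell(\partial A^*)\leqslant\ell(\partial A),\qquad\big||A^*|-|A|\big|\leqslant\ell(\partial A).
\end{equation}
Indeed, the difference of the areas is the sum of the signed areas swept out when each boundary curve is homotoped to its geodesic, to a point or into a cusp. In the cover defined by that curve, the area form has a primitive of norm at most $1$ whose integral vanishes at the end of the homotopy. So each signed area is at most the length of the curve.

Suppose $A$ is connected. Then either $\pi_1(A)$ has abelian image and $A^*$ is empty, or the image is the subgroup of a piece $Y$ with $A^*=\overline Y$ and $\ell(\partial Y)\leqslant\ell(\partial A)$.

We also use a standard consequence of the collar lemma \cite[Chapters 4 and 6]{Bu}: the closure of a piece of area at most $L$ contains $O_L(1)$ simple closed geodesics of length at most $L$.

\section{Preliminary Volume Computations}\label{sec:prelim}

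Put $u_{g,n}=V_{g,n+2}/n!$, with $u_{0,0}=0$. Both terms on the right of (\ref{eq:kdv}) are at most $V_{g,n+2}$, so
\begin{equation}\label{eq:conv}
V_{g-1,n+4}\leqslant V_{g,n+2},\qquad\sum_{\substack{g_1+g_2=g\\n_1+n_2=n}}u_{g_1,n_1}u_{g_2,n_2}\leqslant u_{g,n}.
\end{equation}
With Lemma \ref{lem:basic} this gives, whenever the terms are non-zero,
\begin{equation}\label{eq:steps}
\frac{V_{g,n}}{n!}\asymp\frac{u_{g,n}}{\chi^2},\qquad\frac{u_{g,n-1}}{u_{g,n}}\asymp\frac n{2g+n},\qquad\frac{u_{g-1,n}}{u_{g,n}}\ll\frac1{\chi^2}.
\end{equation}

The next lemma describes the complement of a connected subsurface of genus $g_0$ with $m$ cusps. Fix $g_0,m\geqslant0$ and $k_1,\dots,k_q\geqslant1$; implied constants may depend on these. A \emph{splitting} is a tuple $(g_i,n_i)_{i\leqslant q}$ with
\[
\chi_i=2g_i-2+n_i+k_i>0,\qquad\sum_in_i=n-m,\qquad\sum_i(g_i+k_i-1)=g-g_0.
\]
Its \emph{weight} is
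\[
\omega=\frac{n!}{V_{g,n}}\prod_{i=1}^q\frac{V_{g_i,n_i+k_i}}{n_i!}.
\]
We call it \emph{planar} if $g_0=0$, every $k_i=1$, and $g_i=0$ for all $i$ except possibly the index with the largest $\chi_i$.

\begin{lem}\label{lem:split}
Let $K\geqslant1$ and let $\chi$ be large.
\begin{enumerate}
\item The total weight of all splittings is $O(\chi)$.
\item The splittings with $\chi_i\geqslant K$ for two or more indices have total weight $O(\chi/K)$.
\item The remaining splittings that are not planar have total weight $O_K(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $h_i=g_i+k_i-1$. By Lemma \ref{lem:basic} and (\ref{eq:conv}),
\[
V_{g_i,n_i+k_i}\ll\chi_i^{-k_i}V_{g_i,n_i+2k_i}\leqslant\chi_i^{-k_i}V_{h_i,n_i+2}.
\]
Hence
\[
\omega\ll\chi^2\Big(\prod_i\chi_i^{-k_i}\Big)\,p,\qquad p=\frac{\prod_iu_{h_i,n_i}}{u_{g,n}}.
\]
By (\ref{eq:conv}) and (\ref{eq:steps}), the sum of $p$ over all splittings is at most $u_{g-g_0,n-m}/u_{g,n}\ll1$. The largest $\chi_i$ is $\gg\chi$, and the first two claims follow.

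For the third, say $\chi_i<K$ for $i\geqslant2$. There are $O_K(1)$ such splittings, and (\ref{eq:steps}) gives $\omega\ll_K\chi^{2-k_1-2(g-h_1)}$. The exponent is positive only if $k_1=1$ and $h_1=g$. In that case $g_0=0$ and $h_i=0$ for $i\geqslant2$, so the splitting is planar.
\end{proof}

\section{Asymptotics of Intersection Numbers}\label{sec:int}

\subsection{The parameters}

For $t\in[0,t_c]$ define the entire function
\[
\Theta_t(w)=\int_0^1\varphi\big(tv^2+w(1-v^2)\big)\,\dd v .
\]
Note that $t_c<1$. Comparing power series shows that $\Theta_0(w)=\sin(\pi\sqrt w)/(\pi\sqrt w)$.

\begin{lem}\label{lem:param}
The function $\Theta_t$ has exactly one zero $\sigma=\sigma(t)$ in $|w|\leqslant1$. It is simple and lies in $[t,1]$. With $\nu(t)=\int_0^1Z(r_v)\,\dd v$, the map $t\mapsto Z(t)/\nu(t)$ is an increasing homeomorphism from $[0,t_c]$ to $[0,1]$.
\end{lem}

\begin{proof}
The product formula for $J_1$ gives $-\varphi'(r)=\frac{\pi^2}4\prod_k(1-x_kr)$, where $x_k=\pi^2/j_{1,k}^2$ and the $j_{1,k}$ are the positive zeros of $J_1$. Here $\sum x_k=\pi^2/8$, and $x_k<0.7$ because $j_{1,1}>3.8$. For $|r|\leqslant1$ the argument of the product therefore has absolute value at most
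\[
\sum_k\arcsin x_k\leqslant1.11\cdot\frac{\pi^2}8<\frac\pi2 .
\]
So $\operatorname{Re}\varphi'<0$, and hence $\operatorname{Re}\Theta_t'<0$, on the closed unit disc. It follows that $\Theta_t$ is injective there. Since $\Theta_t(t)=\varphi(t)\geqslant0$ and $\Theta_t(1)\leqslant\Theta_0(1)=0$, the first two assertions follow. The function $\sigma(t)$ is smooth, and $\sigma(t_c)=t_c$.

Let $t<t_c$, and let dots denote derivatives in $t$. Write $\langle\cdot\rangle$ for the average over $v\in[0,1]$ with weight $-\varphi'(r_v)>0$, and put $\beta=\langle v^2\rangle$. Differentiating $\Theta_t(\sigma)=0$ gives $\dot r_v=(v^2-\beta)/(1-\beta)$. The function $y(v)=\varphi(r_v)$ has integral zero, so $Z'=\varphi/8$ and integration by parts give
\[
8(1-\beta)\dot\nu=\int_0^1v^2y\,\dd v=\int_0^1\frac{v-v^3}3\,y'\,\dd v,\qquad8\dot Z=y(1)=\int_0^1vy'\,\dd v .
\]
As $y'(v)=-2(\sigma-t)v\varphi'(r_v)$ and $\langle v^4\rangle\geqslant\beta^2$, we obtain
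\[
\frac{\dot\nu}{\dot Z}=\frac{\langle v^2(1-v^2)\rangle}{3\beta(1-\beta)}\leqslant\frac13 .
\]
Thus $\nu-Z$ decreases strictly, reaching $0$ at $t_c$, while $Z$ increases strictly from $0$. This proves the last assertion.
\end{proof}

In particular (\ref{eq:param}) has a unique solution. The function $\alpha\mapsto\mu_\alpha$ is continuous and strictly increasing, with $\mu_\alpha\asymp\alpha$ and $\mu_1=\mu_c<1$.

\subsection{The limiting recursion}

Fix a sequence of density $\alpha>0$, so that $n\asymp\chi$, and fix a tuple $\mathbf e$ of length $p\geqslant0$. By Lemma \ref{lem:basic} we may pass to a subsequence along which the limits
\[
c_d(m)=\lim\frac{n^m\,[\tau_d\tau_{\mathbf e}\tau_0^{n-m-p-1}]_{g,n-m}}{V_{g,n}}
\]
exist for all $d,m\geqslant0$. We put $c_{-1}(m)=0$.

\begin{lem}\label{lem:limrec}
For all $d,m\geqslant0$,
\begin{align}
c_d(m)-c_{d+1}(m)&=\sum_{L\geqslant0}b_L\Big(8c_{d+L-1}(m+1)+32\sum_{j\geqslant2}\ \sum_{k+k'=d+L-2}w_{k,j}\,c_{k'}(m+j)\Big),\label{eq:M}\\
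c_0(m+1)&=\alpha\sum_{l\geqslant1}\delta_l\,c_l(m).\label{eq:D}
\end{align}
\end{lem}

\begin{proof}
Equation (\ref{eq:D}) is the limit of (\ref{eq:dil}), by dominated convergence. For (\ref{eq:M}), apply (\ref{eq:mirz}) at $(g,n-m)$ and multiply by $n^m/V_{g,n}$. We consider the three terms of (\ref{eq:sigma}) in turn, with constants depending on $m$ and $\mathbf e$.

In the first term, the indices belonging to $\mathbf e$ contribute $O(1/\chi)$. The other $n-O(1)$ indices contribute $8c_{e-1}(m+1)$ in the limit.

The second term is $O((e+1)/\chi)$, because $V_{g-1,n-m+1}\leqslant V_{g,n-m-1}$.

In the third term, bound each bracket by a volume and apply Lemma \ref{lem:split} with genus $g_0=0$, one cusp and $k_1=k_2=1$. The terms with $\chi_1,\chi_2\geqslant K$ contribute $O((e+1)/K)$. Among the others, those whose small side has positive genus contribute $O_K((e+1)/\chi)$. So do those whose small side carries an index of $\mathbf e$, since the number of ways to choose its marked points drops by a factor of order $n$. In each remaining term, one of the two sides has genus zero and carries $j$ copies of $\tau_0$, which can be chosen in $(1+o(1))n^j/j!$ ways. Letting $\chi\to\infty$ and then $K\to\infty$ gives the double sum in (\ref{eq:M}).

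Finally, these bounds show that the normalised $\Sigma_e$ is $O(e+1)$. Since $b_L\ll4^{-L}$, we may pass to the limit in the sum over $L$.
\end{proof}

\subsection{Computing the constants $C_d$}

\begin{lem}\label{lem:WH}
Let $\mu=Z(t)$ with $t\in[0,t_c]$. Suppose that $(C_d)_{d\geqslant0}$ is bounded, that $C_0=1$ and $C_{-1}=0$, and that for all $d\geqslant0$,
\begin{equation}\label{eq:WH}
C_d-C_{d+1}=\sum_{L\geqslant0}b_L\Big(8\mu C_{d+L-1}+32\sum_{k+k'=d+L-2}W_k(\mu)C_{k'}\Big).
\end{equation}
Then, with $r_v=tv^2+\sigma(t)(1-v^2)$,
\begin{equation}\label{eq:Cd}
C_d=\frac{(2d+1)!}{4^d\,d!^2}\int_0^1r_v^d\,\dd v .
\end{equation}
\end{lem}

\begin{proof}
The series $C(w)=\sum C_dw^{-d-1}$ and $W(w)=\sum W_k(\mu)w^{-k-1}$ converge for $|w|>1$, since $W_k\leqslant W_0$. Equation (\ref{eq:WH}) says that the Laurent series on $1<|w|<4$ of
\[
(1-w)C-\frac{8b}w(\mu+4W)C=2b\Big(\Theta_0(w)-\frac4w(\mu+4W)\Big)C
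\]
has no negative powers. Integrating Theorem \ref{thm:g0} in $x$, with $\dd x=\varphi(r)\,\dd r/8$, gives
\[
\frac4w(\mu+4W)=\frac1{2w}\int_0^t\frac{\varphi(r)\,\dd r}{\sqrt{1-r/w}}.
\]
For real $w>1$, the substitution $r=w(1-v^2)$ shows that the same integral over $[0,w]$ equals $\Theta_0(w)$. The substitution $r=w-(w-t)v^2$ in the integral over $[t,w]$ then gives
\[
\Theta_0(w)-\frac4w(\mu+4W)=\sqrt{1-t/w}\;\Theta_t(w),
\]
and this identity extends to $|w|>1$.

Put $Q(w)=\sqrt{1-t/w}\,C(w)$. As $b$ has no zeros, $\Theta_tQ$ extends holomorphically to $|w|<4$. By Lemma \ref{lem:param}, $Q$ is therefore meromorphic on $\mathbb C$, with at most a simple pole at $\sigma$ and no other pole. Since $wQ(w)\to1$ at infinity, $Q(w)=1/(w-\sigma)$. Hence
\[
\sum_{d\geqslant0}C_dz^d=\frac1{(1-\sigma z)\sqrt{1-tz}}=\int_0^1(1-r_vz)^{-3/2}\,\dd v ,
\]
which is (\ref{eq:Cd}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:vol}}

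\begin{proof}
Let $\mathcal C$ be the set of non-negative arrays satisfying (\ref{eq:M}), and let $(Tc)_d(m)=c_d(m+1)$. Clearly $T\mathcal C\subset\mathcal C$. Keeping only the first term with $L=1$ in (\ref{eq:M}) gives $c_d(m)\geqslant8b_1c_d(m+1)\geqslant c_d(m+1)$. By linearity, $(1-T)\mathcal C\subset\mathcal C$ as well.

Let $c$ be the array of Lemma \ref{lem:limrec}. Then $(1-T)^jc\in\mathcal C$ for every $j$, and elements of $\mathcal C$ are non-increasing in $d$. So the sequences $m\mapsto c_d(m)$ and $m\mapsto c_d(m)-c_{d+1}(m)$ are completely monotone. By Hausdorff's moment theorem, there are a finite measure $\rho$ on $[0,1]$ and measurable functions $1=C_0\geqslant C_1\geqslant\dots\geqslant0$ such that
\[
c_d(m)=\int\mu^mC_d(\mu)\,\dd\rho(\mu).
\]

By monotone convergence, the two sides of (\ref{eq:M}) are the $m$th moments of two finite measures on $[0,1]$. These measures must coincide. So for $\rho$-almost every $\mu$, equation (\ref{eq:WH}) holds with both sides finite. Taking $d=2$ shows that $W_0(\mu)<\infty$. Thus $\mu=Z(t)$ for some $t\in[0,t_c]$, and $C_d(\mu)$ is given by (\ref{eq:Cd}).

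In the same way, (\ref{eq:D}) shows that for $\rho$-almost every $\mu$,
\[
\mu=\alpha\sum_{l\geqslant1}\delta_lC_l(\mu)=-\frac\alpha{2\pi^2}\int_0^1r_v\varphi'(r_v)\,\dd v=\alpha\nu(t).
\]
By Lemma \ref{lem:param}, $\rho$ is concentrated at $\mu_\alpha$. Writing $C_d=C_d(\mu_\alpha)$, we conclude that
\[
c_d(m)=\mu_\alpha^m\,C_d\,c_0(0)
\]
for every subsequential limit.

For empty $\mathbf e$ we have $c_0(0)=1$, and $c_0(1)=\mu_\alpha$ is the first claim of the theorem. Induction on the length of $\mathbf e$ gives
\[
\frac{[\tau_{d_1}\cdots\tau_{d_k}\tau_0^{n-k}]_{g,n}}{V_{g,n}}\to C_{d_1}\cdots C_{d_k}.
\]
The second claim follows from (\ref{eq:poly}) and Lemma \ref{lem:basic}, because (\ref{eq:Cd}) gives $\sum_dC_d(\ell/2)^{2d}/(2d+1)!=f_\alpha(\ell)$.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

\subsection{Counting discs}

In this subsection and the next, a simple closed geodesic also counts as a piece, with area zero and two boundary components. A piece is \emph{$L$-bounded} if its area and boundary length are at most $L$. It is \emph{enclosed} by a disc $D$ if $Y\subset\overline D$ and $\partial D\subset\partial Y$. When $\chi$ is large compared with $K$, a piece is enclosed by at most one disc with at most $K$ cusps, because $X\setminus\overline D$ must be the largest component of $X\setminus\overline Y$.

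\begin{lem}\label{lem:pieces}
Let $\chi$ be large. The expected number of $L$-bounded pieces is $O_L(\chi)$. The expected number of those not enclosed by a disc with at most $K$ cusps is $O_L(\chi/K)+O_{K,L}(1)$. For $\ep\leqslant1$, the expected number of simple closed geodesics of length at most $\ep$ is $O(\ep^2\chi)$.
\end{lem}

\begin{proof}
An $L$-bounded piece $Y$ has one of $O_L(1)$ topological types. Let $\overline Y$ have genus $g_0$ and $m$ cusps, and let the $i$th component of its complement be attached along $k_i$ curves. The types of these components form a splitting. By Theorem \ref{thm:mif} and Lemma \ref{lem:basic}, the expected number of pieces with a given splitting is $O_L(\omega)$. For geodesics of length at most $\ep$ it is $O(\ep^2\omega)$.

If the splitting is planar and all but one of the $\chi_i$ are less than $K'$, then $Y$ is enclosed by a disc with $O_L(K')$ cusps. Now apply Lemma \ref{lem:split}, with $K'$ a suitable multiple of $K$.
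\end{proof}

On the space of isometry classes of discs, define the measure
\[
\Lambda_\alpha=\frac\alpha{2\pi}\sum_{m\geqslant2}\frac{\mu_\alpha^{m-1}}{m!}\;\ell f_\alpha(\ell)\,\dd\ell\;\dd\mathrm{Vol}_{\M_{0,m+1}(\ell)}.
\]

\begin{prop}\label{prop:discs}
Fix $K$ and $L$. Let $\Psi$ be measurable, with $|\Psi|\leqslant1$, and supported on discs with at most $K$ cusps and boundary length at most $L$. Along a sequence of density $\alpha$, uniformly in $\Psi$,
\[
\E\Big|\frac1{|X|}\sum_{D\subset X}\Psi(D)-\int\Psi\,\dd\Lambda_\alpha\Big|\to0 .
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:mif}, the discs with $m$ cusps have intensity
\[
\binom nm\frac{V_{g,n-m+1}(\ell)}{V_{g,n}}\;\ell\,\dd\ell\;\dd\mathrm{Vol}_{\M_{0,m+1}(\ell)}.
\]
If $\alpha=0$, the density here is $O_{K,L}(n^m\chi^{1-m})=o(\chi)$ and we are done.

Let $\alpha>0$. By Theorem \ref{thm:vol}, the density is $(1+o(1))\,n\mu_\alpha^{m-1}f_\alpha(\ell)/m!$, so the mean converges. For ordered pairs of disjoint discs, the corresponding density is
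\[
\frac{n!}{m!\,m'!\,(n-m-m')!}\,\frac{V_{g,n-m-m'+2}(\ell,\ell')}{V_{g,n}}=(1+o(1))\,n^2\,\frac{\mu_\alpha^{m+m'-2}}{m!\,m'!}\,f_\alpha(\ell)f_\alpha(\ell'),
\]
which is asymptotically the product of the two single densities.

If two of our discs meet, then by (\ref{eq:straight}) both lie in the closure of an $O_{K,L}(1)$-bounded piece. Such a piece contains $O_{K,L}(1)$ of our discs. By Lemma \ref{lem:pieces}, the expected number of such pairs is $O_{K,L}(\chi)$. Hence the variance of the sum is $o(\chi^2)$.
\end{proof}

\subsection{Expanding in short loops}

Fix a point $o\in\HH$ and a unit vector there. A unit tangent vector $\xi\in T^1X$ determines a group $\Gamma=\Gamma_\xi<\mathrm{PSL}_2(\mathbb R)$ with $X=\Gamma\backslash\HH$, such that the fixed vector projects to $\xi$. Let $\Gamma^R$ be the set of $\gamma\in\Gamma\setminus\{1\}$ with $d(o,\gamma o)\leqslant R$. The ball of radius $R/2$ about the base point is determined by $\Gamma^R$.

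Let $P^R(\Gamma)$ be the set of primitive elements of $\Gamma^R$. It determines $\Gamma^R$, since $d(o,\gamma^ko)$ increases with $k\geqslant1$. Moreover, its cardinality is at most some $N=N(R)$. Indeed, if a non-trivial element moves $o$ by less than a small constant depending on $R$, the Margulis lemma puts all of $\Gamma^R$ in one cyclic group. Otherwise the orbit of $o$ is uniformly separated, and a packing argument applies.

Let $F$ be a measurable function on finite subsets of $\mathrm{PSL}_2(\mathbb R)$ with $|F|\leqslant1$. By M\"obius inversion,
\begin{equation}\label{eq:mob}
F(P^R)=\sum_{S\subset P^R}\widetilde F(S),\qquad\widetilde F(S)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}F(S'),
\end{equation}
and $|\widetilde F(S)|\leqslant2^N$. We normalise the Liouville measure $\dd\xi$ so that it projects to area.

\begin{lem}\label{lem:unfold}
There are a number $\Phi_0$ and a function $\Phi$ on isometry classes of pieces, depending only on $F$ and $R$, such that
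\[
\int_{T^1X}F\big(P^R(\Gamma_\xi)\big)\,\dd\xi=|X|F(\emptyset)+n\Phi_0+\sum_{Y\subset X}\Phi(Y).
\]
Both $\Phi_0$ and $\Phi$ are $O_R(1)$, and $\Phi$ is supported on $L$-bounded pieces for some $L=L(R)$.
\end{lem}

\begin{proof}
We attach a subgroup $H(S)$ to each non-empty $S\subset P^R$. If $S$ generates the cyclic group of a cusp or of a simple closed geodesic, let $H(S)$ be that group.

Otherwise, let $H(S)$ be the smallest piece subgroup containing $S$. This exists. If two piece subgroups contain $S$, the corresponding convex regions of $\HH$ overlap. Their intersection projects to an embedded subsurface with non-abelian fundamental group, and its straightening is a piece whose subgroup is the intersection of the two. Since $\Gamma$ is itself a piece subgroup and descending chains terminate, there is a smallest one.

Let $Y$ be a cusp or a piece, with subgroup $H$, and put $\widehat Y=H\backslash\HH$. Since $H$ contains the roots of its elements, $P^R(\Gamma)\cap H=P^R(H)$. For $S\subset P^R(H)$, the condition $H(S)=H$ depends only on $H$ and $S$, because the pieces of $X$ inside $Y$ are the pieces of $Y$. Since $H$ is its own normaliser, pairs consisting of a vector $\xi\in T^1X$ and a subgroup of $\Gamma_\xi$ representing $Y$ correspond bijectively to vectors in $T^1\widehat Y$. Integrating (\ref{eq:mob}) therefore gives the formula, with
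\begin{equation}\label{eq:Phi}
\Phi(Y)=\int_{T^1\widehat Y}\ \sum_{\substack{\emptyset\ne S\subset P^R(H_\xi)\\H(S)=H_\xi}}\widetilde F(S)\,\dd\xi ,
\end{equation}
and with $\Phi_0$ the same integral for a cusp. The integrand is at most $4^N$ in absolute value.

If $H$ is cyclic, the generator moves points by at most $R$ only on a region of $\widehat Y$ of area at most $4\sinh(R/2)$. For a geodesic, this region is empty unless the length is at most $R$.

Now suppose that $H$ is not cyclic and $H(S)=H$. Let $o'$ be the point nearest to $o$ in the convex hull of the limit set of $H$. The nearest point projection is $1$-Lipschitz and $H$-equivariant. So the geodesic segments from $o'$ to $\gamma o'$, for $\gamma\in S$, project to loops of length at most $R$ in the completion of $Y$. Perturb them into the interior and take a thin neighbourhood of their union. By minimality, its straightening is $\overline Y$. Thus $Y$ is $(2NR+1)$-bounded by (\ref{eq:straight}).

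Finally, if $o$ lies in the half-plane beyond a boundary line of the convex hull, some element of $S$ does not preserve that line. It moves $o$ by at least $2d(o,o')$, so $d(o,o')\leqslant R/2$. The integrand in (\ref{eq:Phi}) is therefore supported over a region of area at most $|Y|+\ell(\partial Y)\sinh(R/2)$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For a disc $D$, let $\Psi(D)$ be the sum of $\Phi(Y)$ over the pieces enclosed by $D$, including the geodesic $\partial D$. This depends only on the isometry class of $D$, and it vanishes if $\ell(\partial D)>L(R)$. Let $\Psi_K$ be its restriction to discs with at most $K$ cusps, so that $\Psi_K=O_{K,R}(1)$. By Lemmas \ref{lem:unfold} and \ref{lem:pieces} and Proposition \ref{prop:discs},
\[
\limsup\ \sup_{|F|\leqslant1}\E\Big|\frac1{|X|}\int_{T^1X}F\big(P^R(\Gamma_\xi)\big)\,\dd\xi-F(\emptyset)-\frac\alpha{2\pi}\Phi_0-\int\Psi_K\,\dd\Lambda_\alpha\Big|\ll_R\frac1K .
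\]
It follows that the averages converge in $L^1$, uniformly in $F$, to the constant
\begin{equation}\label{eq:law}
F(\emptyset)+\frac\alpha{2\pi}\Phi_0+\lim_{K\to\infty}\int\Psi_K\,\dd\Lambda_\alpha .
\end{equation}
In particular, for uniform $\xi$ the laws of $\Gamma_\xi^R$ form a Cauchy sequence in total variation, and their limit depends only on $\alpha$ and $R$.

These limits are consistent as $R$ varies. By Kolmogorov's theorem they define a random locally finite set $\Gamma_\alpha\subset\mathrm{PSL}_2(\mathbb R)$, to which we add the identity. The condition that $\gamma^{-1}\gamma'\in\Gamma$ for all $\gamma,\gamma'\in\Gamma^R\cup\{1\}$ depends only on $\Gamma^{2R}$, so it passes to the limit. So does the absence of elliptic elements. Hence $\Gamma_\alpha$ is almost surely a discrete torsion-free group.

We set $\Su_\alpha=\Gamma_\alpha\backslash\HH$. Then $\E[F(P^R(\Gamma_\alpha))]$ is given by (\ref{eq:law}), and both claims of the theorem follow on taking $R=2r$.
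\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

Throughout this section the density is $\alpha<1$, and constants may depend on it.

\subsection{Splittings are exponentially rare}

\begin{lem}\label{lem:gain}
Let $\alpha_0<1$. There is $c>0$ with the following property. Let $g=g_1+g_2$ and $n=n_1+n_2$, and put $s=2g+n$ and $s_i=2g_i+n_i$. If $n\leqslant\alpha_0s$ and $s_1\leqslant s_2$, then
\[
u_{g_1,n_1}u_{g_2,n_2}\ll_{\alpha_0}e^{-cs_1}u_{g,n}.
\]
\end{lem}

\begin{proof}
For real $g,n\geqslant0$ put
\[
\mathcal H(g,n)=-\int_0^n\log\mu_{y/(2g+y)}\,\dd y .
\]
This function is continuous and homogeneous of degree one. It is concave in $n$ because $\mu_\alpha$ increases. Hence it is concave in $(g,n)$, and superadditive.

The quotient of $u_{g,j-1}/u_{g,j}$ by $\mu_{j/(2g+j)}$ is bounded above and below, by (\ref{eq:steps}). By Theorem \ref{thm:vol}, it tends to $1$ as $2g+j\to\infty$, uniformly when $j/(2g+j)$ is bounded below. We multiply over $j\leqslant n$, starting from (\ref{eq:largeg}), or from $u_{0,1}=1$ if $g=0$. This gives, for all ratios $n/g$,
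\begin{equation}\label{eq:entropy}
\log u_{g,n}=2g\log g+\kappa g+\mathcal H(g,n)+o(2g+n)\qquad\text{as }2g+n\to\infty .
\end{equation}

We may assume that $s$ is large. First let $s_1\leqslant\delta s$, with $\delta$ to be chosen. Fix $\mu_{\alpha_0}<\mu'<\mu''<\mu_c$. Raising first the genus and then the number of cusps, (\ref{eq:steps}) and Theorem \ref{thm:vol} give
\[
u_{g_2,n_2}\leqslant(C/s^2)^{g_1}(\mu')^{n_1}u_{g,n}.
\]
For any $\mu<\mu_c$ we have $\mathcal H(g_1,n_1)\leqslant-n_1\log\mu+O_\mu(g_1)$. Taking $\mu>\mu''$, (\ref{eq:entropy}) gives
\[
u_{g_1,n_1}\ll(Cs_1^2)^{g_1}(\mu'')^{-n_1}.
\]
The product of the two bounds is $\ll(C\delta)^{2g_1}(\mu'/\mu'')^{n_1}u_{g,n}$. We fix $\delta$ with $C\delta<1$, and this case is proved.

Now let $s_1\geqslant\delta s$. By (\ref{eq:entropy}), the logarithm of $u_{g_1,n_1}u_{g_2,n_2}/u_{g,n}$ is $\Delta+o(s)$, where
\[
\Delta=2g_1\log\frac{g_1}g+2g_2\log\frac{g_2}g+\mathcal H(g_1,n_1)+\mathcal H(g_2,n_2)-\mathcal H(g,n).
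\]
If $g_1g_2>0$, then $\Delta<0$ by superadditivity. If $g_1=0$, then
\[
\Delta=\int_{n_2}^n\log\big(\mu_{y/(2g+y)}/\mu_c\big)\,\dd y<0,
\]
and the case $g_2=0$ is symmetric. As $\Delta$ is continuous and homogeneous, compactness gives $\Delta\leqslant-c's$ for some $c'>0$.
\end{proof}

A \emph{bond} is a geodesic multicurve that separates $X$ into exactly two components, with each curve bordering both. Its \emph{inside} is the component of smaller area; in case of a tie we count both.

\begin{lem}\label{lem:bonds}
There is $c>0$ such that for large $\chi$, the expected number of bonds of length at most $L$ whose inside has area $2\pi s$ is $O(\chi se^{-cs}L^2e^{2L})$.
\end{lem}

\begin{proof}
Let the bond have $k$ curves, and let its sides have genus $g_i$, with $n_i$ cusps and area $2\pi\chi_i$. Thus $g_1+g_2+k-1=g$ and $s=\chi_1\leqslant\chi_2$. We claim that, uniformly in $k$,
\begin{equation}\label{eq:bondweight}
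\binom n{n_1}\frac{V_{g_1,n_1+k}V_{g_2,n_2+k}}{V_{g,n}}\ll\chi e^{-cs}.
\end{equation}
If $k=2j+1$, then $V_{g_i,n_i+k}\ll\chi_i^{-1}V_{g_i+j,n_i+2}$ by Lemma \ref{lem:basic} and (\ref{eq:conv}), and the two new genera add up to $g$. The claim follows from Lemma \ref{lem:gain}, (\ref{eq:steps}) and $\chi_2\geqslant\chi/2$. If $k=2j$, then $V_{g_i,n_i+k}\leqslant V_{g_i+j-1,n_i+2}$, and the new genera add up to $g-1$. The claim follows from Lemma \ref{lem:gain} and $u_{g-1,n}\ll\chi^{-2}u_{g,n}$.

For given $k$ and $s$ there are $O(s)$ choices of $(g_1,n_1)$. In Theorem \ref{thm:mif}, the integral over the lengths contributes a factor of at most $e^LL^{2k}/(2k)!$. Summing over $k\geqslant1$ completes the proof.
\end{proof}

\subsection{The isoperimetric inequality}

Call a bond \emph{$\ep$-sparse} if its length is at most $\ep$ times the area of its inside.

\begin{prop}\label{prop:iso}
There are $\ep_0\in(0,1)$ and $C_0>0$ such that for each fixed $\ep\leqslant\ep_0$ the following hold w.h.p.
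\begin{enumerate}
\item The inside of every $\ep$-sparse bond has area at most $C_0\log\chi$. The union $\mathcal B$ of these insides satisfies $|\mathcal B|\leqslant C_0\ep^2|X|\leqslant\frac18|X|$.
\item Let $Y$ be a closed connected subsurface with geodesic boundary. If $|Y|\leqslant\frac34|X|$ and $\ell(\partial Y)\leqslant\frac\ep8|X|$, then $Y$ lies in the closed inside of a bond contained in $\partial Y$.
\item Every subsurface $A$ with compact piecewise smooth boundary and $|A|\leqslant\frac12|X|$ satisfies $|A|\leqslant|\mathcal B|+4\ell(\partial A)/\ep$. If $A$ is connected, then also $|A|\leqslant C_0\log\chi+4\ell(\partial A)/\ep$.
\end{enumerate}
\end{prop}

\begin{proof}
For small $\ep_0$, Lemma \ref{lem:bonds} shows that the expected number of $\ep$-sparse bonds with inside area $2\pi s$ is $O(\ep^2\chi e^{-cs/2})$. This gives the first assertion of (1). It also shows that the sum of the areas of all the insides has expectation $O(\ep^2\chi)$.

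To bound this sum w.h.p., fix $K$ and split it into three parts. The part coming from discs with at most $K$ cusps, divided by $|X|$, converges in $L^1$ to a constant by Proposition \ref{prop:discs}. This constant is $O(\ep^2)$ uniformly in $K$. The other bonds with $s<K$ contribute $O_K(1)$ in expectation, by Lemma \ref{lem:split}(3). Those with $s\geqslant K$ contribute $O(e^{-cK/4}\chi)$ in expectation. Letting $K\to\infty$ and decreasing $\ep_0$ if necessary proves (1).

For (2), the boundary of each component of $X\setminus Y$ is a bond. If one component has area at least $\frac12|X|$, its bond is the one required. Otherwise every component is the inside of its bond. Those that are not $\ep$-sparse have total area less than $\ell(\partial Y)/\ep\leqslant\frac18|X|$. As $|X\setminus Y|\geqslant\frac14|X|$, this forces $|\mathcal B|>\frac18|X|$, contradicting (1).

For (3), we may assume that $\ell(\partial A)\leqslant\frac\ep8|X|$, since otherwise the claims are trivial. By (\ref{eq:straight}), part (2) applies to each component $Y$ of $A^*$. So either $|Y|\leqslant\ell(\partial Y)/\ep$, or $Y$ lies inside an $\ep$-sparse bond. Summing over the components and using (\ref{eq:straight}) gives the first bound. If $A$ is connected there is at most one component, and the second bound follows from (1).
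\end{proof}

The last inequality, with $\ep=\ep_0$, proves Theorem \ref{thm:global}(1).

\subsection{The diameter}

For the inside $Y$ of a bond, let $\Pi(Y)=\prod\ell(\gamma)^{-1}$, the product being over the primitive closed geodesics $\gamma\subset\overline Y$ of length at most $1$. By the collar lemma, these are simple and disjoint.

\begin{lem}\label{lem:collars}
For every $C_1$ there is $C_2$ such that w.h.p.\ $\Pi(Y)\leqslant\chi^{C_2}$ for every bond of length at most $1$ whose inside $Y$ has area at most $C_1\log\chi$.
\end{lem}

\begin{proof}
Fix the type and the boundary lengths of $Y$, with $|Y|=2\pi s$. There are at most $3s/2$ interior geodesics of length at most $1$. The interior factor of $\Pi(Y)$ is at most $\sum_M\prod_{\gamma\in M}\ell(\gamma)^{-1}$, where $M$ runs over the sets of such geodesics.

Integrate this sum over the moduli space of $Y$ using Theorem \ref{thm:mif}. An orbit of multicurves with $j$ components contributes $\int_{[0,1]^j}P(\mathbf x)\,\dd\mathbf x$, for a polynomial $P$ with non-negative coefficients. This is at most $2^j\int_{[0,1]^j}P(\mathbf x)\,x_1\cdots x_j\,\dd\mathbf x$, and the last integral is the contribution of the same orbit to the number of sets $M$. There are at most $2^{3s/2}$ such sets. So the interior factor has mean at most $8^s$.

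The boundary factor of $\Pi(Y)$ cancels $\ell_1\cdots\ell_k$ in Theorem \ref{thm:mif}, leaving an integral over a simplex of volume $1/k!$. By (\ref{eq:bondweight}), the expected sum of $\Pi(Y)$ over our bonds is $\ll\sum_{s\leqslant C_1\log\chi}\chi s8^s$. This is polynomial in $\chi$, and Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}(2)]
A ball of radius $r$ has area at most $\pi e^r$, and $|X^\circ|\gg\chi$. This gives the lower bound.

For the upper bound, we work on the event of Proposition \ref{prop:iso} with $\ep=\ep_0$, and on that of Lemma \ref{lem:collars} with $C_1=C_0$. By Lemma \ref{lem:pieces} we may also assume that every closed geodesic has length at least $1/\chi$.

Let $x\in X^\circ$ and $a(r)=|B(x,r)|$, so that $a'(r)=\ell(\partial B(x,r))$ for almost every $r$. By Proposition \ref{prop:iso}(3), $a'\geqslant\ep_0a/8$ as long as $2C_0\log\chi\leqslant a\leqslant\frac12|X|$. Two balls of area greater than $\frac12|X|$ must meet. It therefore suffices to show that $a(3r_0)\geqslant2C_0\log\chi$, where $r_0=C_3\log\chi$ and $C_3\geqslant2C_0$ is a large constant.

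Suppose not. Then there is $r\in[2r_0,3r_0]$ such that $A=\overline{B(x,r)}$ has boundary length at most $1$. Let $\mathcal G$ be the set of primitive closed geodesics of length at most $1$ that are homotopic into $A$. We claim that
\begin{equation}\label{eq:collarsum}
\sum_{\gamma\in\mathcal G}\log\frac1{\ell(\gamma)}\ll\log\chi ,
\end{equation}
with a constant independent of $C_3$. If $A^*$ is empty, then $\mathcal G$ has at most one element and the claim is clear. Otherwise, by Proposition \ref{prop:iso}(2), $A^*$ lies inside a bond of length at most $1$. Its inside has area at most $C_0\log\chi$ if the bond is $\ep_0$-sparse, and at most $1/\ep_0$ if not. So (\ref{eq:collarsum}) follows from Lemma \ref{lem:collars}.

Since $|A|<|X^\circ|$, some point of $X^\circ$ lies outside $A$. Take a shortest path from $x$ to this point, and mark points at spacing $2$ along its initial segment of length $r_0$. The path stays within bounded distance of $X^\circ$. So for a small absolute constant $c_0$, each marked point either has injectivity radius at least $c_0$, or lies in the collar of some $\gamma\in\mathcal G$ with $\ell(\gamma)\leqslant\frac12$.

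Points of the first kind are the centres of disjoint embedded balls of radius $c_0$ in $A$, so there are $O(\log\chi)$ of them. The collar of $\gamma$ has diameter $O(\log(1/\ell(\gamma)))$ and the path is minimising. By (\ref{eq:collarsum}), there are also $O(\log\chi)$ points of the second kind. Thus $r_0\ll\log\chi$ with a constant independent of $C_3$, which is a contradiction for large $C_3$.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

\begin{proof}
For $\alpha=0$, formula (\ref{eq:law}) reduces to $F(\emptyset)$, so $\Su_0=\HH$. Taking $g=0$ in Theorem \ref{thm:local} identifies $\Su_1$ with the limit in \cite[Theorem 1]{BC}. The base point lies in a unit horoball exactly when some parabolic element moves it by less than $2\operatorname{arcsinh}\frac12$. On $X$ this has probability $n/|X|$, which tends to $\alpha/2\pi$. Now let $0<\alpha<1$.

\emph{Every simple closed geodesic of $\Su_\alpha$ bounds a disc.} Let $\mathcal E_R$ be the event that some simple closed geodesic of length at most $R$, meeting $B(o,R)$, does not. Such a geodesic is either non-separating, or each of its sides has positive genus or infinite area.

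Fix $K$. On $\mathcal E_R$, some ball about $o$ contains a certificate that the geodesic bounds no disc with at most $K$ cusps. This is either a closed curve crossing it once, or, on each side, an adjacent connected region of positive genus or of area greater than $2\pi K$. The certificate remains valid in any surface containing the same ball. The $R$-neighbourhood of the geodesic has area $O_R(1)$. Hence, by the convergence in total variation and Lemma \ref{lem:pieces}, $\mathbb P(\mathcal E_R)\ll_R1/K$. As $K$ is arbitrary, $\mathbb P(\mathcal E_R)=0$.

It follows that $\Su_\alpha$ has genus zero. It also has at most one end that is not a cusp, since two such ends would be separated by a simple closed geodesic with infinite area on both sides.

\emph{There is a cusp.} Let $0<\delta<\alpha/4\pi$, and choose $\ep\leqslant\ep_0$ with $C_0\ep^2\leqslant\delta/2$. By Proposition \ref{prop:iso}(3), applied to a subsurface or its complement, w.h.p.\ every $A$ with $\delta|X|\leqslant|A|\leqslant(1-\delta)|X|$ has $\ell(\partial A)\geqslant\ep\delta|X|/8$.

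The union of the unit horoballs has area $n\geqslant\delta|X|$. By the coarea formula, its neighbourhood of radius $8/(\ep\delta)$ has area at least $(1-\delta)|X|$. At each point of this neighbourhood, some parabolic element has displacement $O_\delta(1)$. So $\Gamma_\alpha$ contains a parabolic element with probability at least $1-\delta$, and hence almost surely.

\emph{There are infinitely many cusps.} The event that $\Gamma^R$ generates a lattice of covolume at most $M$ has probability zero on $X$ once $|X|>M$. Hence $\Su_\alpha$ has infinite area almost surely.

As a local limit of uniformly pointed surfaces of finite area, $\Su_\alpha$ satisfies the mass transport principle \cite{AB}. On the event that there are finitely many cusps, let each point spread a unit mass uniformly over the unit horoballs. The expected mass sent by $o$ is the probability of this event. The expected mass received by $o$ is $0$ or $\infty$, since the area is infinite. So the event has probability zero.

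Thus $\Su_\alpha$ has genus zero, and its ends consist of infinitely many cusps together with a single accumulation point. By the classification of non-compact surfaces \cite{Ri}, it is homeomorphic to $\mathbb R^2\setminus\mathbb Z^2$.
\end{proof}

\end{document}
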